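\documentclass[a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,enumerate,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand\dd{\mathop{}\!\mathrm{d}}
\newcommand{\C}{\mathbb C}
\newcommand{\hC}{\widehat{\mathbb C}}
\newcommand{\hD}{\widehat D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{Existence and uniqueness for the Beltrami equation\\ with integrable distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

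\begin{abstract}
We prove that a Beltrami equation with locally integrable distortion has a homeomorphic solution if and only if every point has zero capacity with respect to the continuous functions of finite energy. In particular, local solvability implies global solvability. We also show that the solution is unique up to conformal maps if and only if $\int du\wedge dv=0$ for all compactly supported continuous functions $u,v$ of finite energy. This is the counterpart, for Beltrami coefficients, of the equivalence between conformal and $W^{1,2}$-removability. The distortion may be unbounded on every open set.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

A \emph{Beltrami coefficient} on a domain $D\subseteq\C$ is a measurable function $\mu$ with $|\mu|<1$ almost everywhere. Its \emph{distortion} is $K=(1+|\mu|)/(1-|\mu|)$. A \emph{homeomorphic solution} of the Beltrami equation
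\begin{equation}\label{eq:beltrami}
\bar\partial f=\mu\,\partial f
\end{equation}
is a continuous injection $f:D\to\C$ of class $W^{1,1}_{\loc}$ that satisfies~\eqref{eq:beltrami} almost everywhere. For bounded $K$, the measurable Riemann mapping theorem provides such a solution, unique up to post-composition by a conformal map~\cite{Mor38,AB60}. For unbounded $K$, both existence and uniqueness can fail. We refer to~\cite[Chapter 20]{AIM09} and~\cite{GRSY12} for accounts of this degenerate case.

The equation comes with a Dirichlet integral. For real $u\in W^{1,1}_{\loc}(D)$, set
\[ \cE(u)=\int_D\frac{4|\bar\partial u-\mu\,\partial u|^2}{1-|\mu|^2}\dd A . \]
Let $\cF$ be the space of \emph{continuous} $u\in W^{1,1}_{\loc}(D)$ with $\cE(u)<\infty$ that tend to zero at the boundary of $D$ in $\hC$. We call $z\in D$ \emph{polar} if, for every neighborhood $U$ of $z$,
\[ \inf\{\cE(u):u\in\cF,\ \supp u\subset U,\ u(z)=1\}=0 . \]

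Many sufficient conditions for existence are known. Lehto's theorem~\cite{Leh70}, in the form given in~\cite[Section 20.9]{AIM09}, assumes that $K$ is locally integrable and that $\int_0(\int_{\partial B(z,r)}K)^{-1}\dd r=\infty$ for every $z$. David~\cite{Dav88} treated exponentially integrable $K$. Refinements were obtained by Brakalova and Jenkins~\cite{BJ98}, Iwaniec and Martin~\cite{IM08}, and Gutlyanski\u{\i}, Martio, Sugawa and Vuorinen~\cite{GMSV05}, among others. Lehto's method also underlies the random conformal weldings of~\cite{AJKS11}. His condition makes points polar by means of radial Lipschitz test functions. However, Lipschitz functions need not be dense in a degenerate energy space~\cite{Zhi98}, and no condition that works through Lipschitz test functions can be necessary (Proposition~\ref{prop:example}). In the related setting of metric surfaces, Rajala~\cite{Raj17} characterized the existence of a quasiconformal parametrization. His criterion combines a condition at points with modulus bounds for all quadrilaterals.

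Uniqueness is parallel to conformal removability, where the Cauchy--Riemann equation is imposed off a compact set. Liu~\cite{Liu26} proved that the Brownian graph is not conformally removable. He did so by turning a continuous function that has finite energy off the graph, but is not Sobolev across it, into a non-M\"obius homeomorphism. That this is always possible was a longstanding conjecture~\cite{JS00}. Ntalampekos~\cite{Nta26} recently deduced it from the totally disconnected case announced by OpenAI~\cite{OAI26}. These arguments use an open set on which the conformal structure is regular. A Beltrami coefficient need not have one.

Our main result settles the existence problem for locally integrable distortion.

\begin{theorem}\label{thm:main}
Let $\mu$ be a Beltrami coefficient on a domain $D\subseteq\C$ with $K\in L^1_{\loc}(D)$. Then~\eqref{eq:beltrami} has a homeomorphic solution if and only if every point of $D$ is polar.
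\end{theorem}

Necessity is elementary. Sufficiency is contained in the next statement, which gives additional control of the solution.

\begin{theorem}\label{thm:construction}
Suppose that $K\in L^1_{\loc}(D)$ and that every point is polar. Let $u\in\cF$ have compact support, and let $\epsilon>0$. Then there are a homeomorphic solution $f$ and a function $\tilde u\in\cF$ such that
\begin{enumerate}[(a)]
\item $f^{-1}\in W^{1,2}_{\loc}$, and both $f$ and $f^{-1}$ map null sets to null sets;
\item $\|\tilde u-u\|_\infty+\cE(\tilde u-u)^{1/2}<\epsilon$, and $\tilde u\circ f^{-1}$, extended by zero, belongs to $W^{1,2}(\hC)$.
\end{enumerate}
\end{theorem}

Part (b) turns functions of finite energy into new solutions, and this leads to a characterization of uniqueness.

\begin{theorem}\label{thm:uniqueness}
Suppose that $K\in L^1_{\loc}(D)$ and that~\eqref{eq:beltrami} has a homeomorphic solution $f$. The following are equivalent.
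\begin{enumerate}[(a)]
\item Every homeomorphic solution is a conformal map composed with $f$.
\item Every continuous solution in $W^{1,1}_{\loc}(D)$ with locally integrable Jacobian is a holomorphic function of $f$.
\item $\int_D du\wedge dv=0$ for all compactly supported $u,v\in\cF$.
\end{enumerate}
\end{theorem}

To the best of our knowledge, these are the first conditions that are both necessary and sufficient in this class. We do not treat non-integrable distortion. That assumption is forced, however, if one asks for $f^{-1}\in W^{1,2}_{\loc}$. In that case $J_f>0$ almost everywhere, and a change of variables gives $\int_A K\le\int_{f(A)}|Df^{-1}|^2$.

Since polarity is a local property, Theorem~\ref{thm:main} has the following consequence. It does not follow from the uniformization theorem, because two local solutions need not differ by a conformal map.

\begin{corollary}\label{cor:local}
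Suppose that $K\in L^1_{\loc}(D)$. If every point has a neighborhood on which~\eqref{eq:beltrami} has a homeomorphic solution, then it has one on $D$.
\end{corollary}

We now outline the proofs. We construct the inverse of $f$. A \emph{model} is a monotone map $\Pi$ onto $D$ that carries the standard conformal structure to $\mu$. It \emph{retains} a function $u\in\cF$ if $u\circ\Pi$ is a Sobolev function with the same energy. A model that retains test functions of small energy at every point is injective. The difficulty is that these functions cannot in general be retained together, because two of them may map a null set onto a set of positive area. If this does not happen, we call them \emph{compatible}. Proposition~\ref{prop:model} shows that every countable compatible family is retained by a model whose Jacobian is positive almost everywhere.

The hypothesis of polarity is used only once. By decomposing flows into arcs, we show that the annihilator of $\cF$ is spanned by continuous functions that are compatible with all of $\cF$ (Proposition~\ref{prop:stream}). If a model retains these functions, its possibly discontinuous inverse can be approximated by continuous maps. We then collapse the small set on which the approximation takes place. This transports any finite family of smooth functions from the model to a compatible family on $D$ (Proposition~\ref{prop:transfer}). Alternating the two constructions produces the required test functions.

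The idea of carrying compatible test functions through a sequence of extremal models appears in~\cite{OAI26}, for a compact totally disconnected singular set and with models obtained from circle domains. We do not use the results of that paper or of~\cite{Nta26}. The first two steps of Proposition~\ref{prop:model} adapt the classical theory of surfaces of finite Lebesgue area~\cite{Mor35,Fed55,Ces56}. The collapsing construction is due to Alberti, Cs\"ornyei and Preiss~\cite{ACP05}.

\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:prelim} contains the background on energy, monotone maps and collapsing. Section~\ref{sec:flows} derives an approximation criterion from polarity, and Section~\ref{sec:models} constructs models. Theorems~\ref{thm:construction} and~\ref{thm:main} are proved in Section~\ref{sec:solutions}. Section~\ref{sec:uniqueness} proves Theorem~\ref{thm:uniqueness} and gives an example.

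\medskip
\noindent\textbf{Basic Notations.}
The area of a planar set $A$ is $|A|$, and $\dd A$ is area measure. Length measure is $\mathsf H^1$, and $J_f$ is the Jacobian of $f$. A planar map has \emph{property (N)} if it sends null sets to null sets. A $2$-form is identified with its density. Squares have sides parallel to the axes. From now on $D$ and $\mu$ are fixed, with $K\in L^1_{\loc}(D)$.

\section{Analytic preliminaries}\label{sec:prelim}

Section~\ref{subsec:energy} sets up the energy space and the notion of compatibility. Section~\ref{subsec:monotone} introduces the maps among which models are sought, and Section~\ref{subsec:collapse} treats the collapse of sets of small area. Polarity is not assumed in this section.

\subsection{Energy and compatible functions}\label{subsec:energy}

For a real covector $\alpha=p\,dz+\bar p\,d\bar z$, put $|\alpha|_\mu^2=4|\bar p-\mu p|^2/(1-|\mu|^2)$. This quadratic form has eigenvalues $K$ and $1/K$, so
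\[ K^{-1}|\alpha|^2\le|\alpha|_\mu^2\le K|\alpha|^2,\qquad |\alpha\wedge\alpha'|\le|\alpha|_\mu|\alpha'|_\mu . \]
A linear map $L$ with $\det L>0$ satisfies~\eqref{eq:beltrami} exactly when $|L^*\xi|_\mu^2=|\xi|^2\det L$ for all covectors $\xi$.

Let $\cH$ be the Hilbert space of measurable $1$-forms on $D$ with $\|\alpha\|^2=\int|\alpha|^2_\mu\dd A<\infty$. The pairing $\int\alpha\wedge\alpha'$ identifies $\cH$ with its dual. Since $K\in L^1_{\loc}$, the space $\cH$ embeds continuously in $L^1_{\loc}$. Set $W=\{u\in W^{1,1}_{\loc}(D):du\in\cH\}$, so that $\cE(u)=\|du\|^2$. With the norm $\|u\|_\infty+\|du\|$, the space $\cF$ is a separable Banach space. It is an algebra and contains the compactly supported Lipschitz functions.

We use the area formula in the following form~\cite{Haj93}. If $P$ is a continuous planar map in $W^{1,1}_{\loc}$ and $A$ is a Borel set, then
\begin{equation}\label{eq:area}
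\int_A|J_P|\dd A\le\int\#\bigl(A\cap P^{-1}(y)\bigr)\dd A(y),
\end{equation}
with equality if $P$ has property (N). The coarea formula also holds for continuous $W^{1,1}_{\loc}$ functions~\cite{MSZ03}.

Two functions $u,v\in\cF$ are \emph{compatible} if the map $(u,v)$ has property (N). A smooth $u$ is compatible with every $v\in\cF$. Indeed, its critical values form a null set. Near a regular point we may take $u$ as a coordinate, and then $v$ is absolutely continuous on almost every level line of $u$.

\subsection{Monotone maps}\label{subsec:monotone}

Let $\hD=D\cup\{*\}$ be the one-point compactification, and let $\pi:\hC\to\hD$ send $\hC\setminus D$ to $*$. Functions in $\cF$ are extended by zero to $\hD$ and to $\hC$. Summing bump functions with small coefficients, we find a smooth $\rho>0$ on $D$ such that the components of $\Xi=(\rho,\rho x,\rho y)$ lie in $\cF$. The map $\Xi$ embeds $\hD$ in $\mathbb R^3$, and we give $\hD$ the induced metric $d_\Xi$. Every $\psi\in C_c^\infty(D)$ is a smooth function of $\Xi$.

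Fix distinct points $a_0,a_1,a_2\in D$. A map $\Pi:\hC\to\hD$ is \emph{admissible} if
\[ \Pi(0)=a_0,\qquad\Pi(1)=a_1,\qquad\Pi(\infty)=*, \]
and $\Pi$ is a uniform limit of maps $\pi\circ h_n$, where the $h_n$ are orientation-preserving homeomorphisms of $\hC$. We write $Y=\Pi^{-1}(D)\subseteq\C$. The restriction $\Pi:Y\to D$ is a proper surjection.

The preimage of a continuum $T\subset D$ is connected. To see this, take $w,w'\in\Pi^{-1}(T)$, join $h_n(w)$ to $h_n(w')$ by continua in shrinking neighborhoods of $T$, and take a Hausdorff limit of their preimages under $h_n$. The same argument applies to the complement of a small open disk in $D$. Thus each fiber $\Pi^{-1}(z)$, $z\in D$, is a continuum with connected complement.

\begin{lemma}\label{lem:compact}
Let $\Pi_n$ be admissible. Suppose that there are continuous $\theta_n\in W^{1,2}(\hC;\mathbb R^3)$ with bounded Dirichlet integrals such that $\|\theta_n-\Xi\circ\Pi_n\|_\infty\to0$. Then a subsequence of $(\Pi_n)$ converges uniformly to an admissible map.
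\end{lemma}

\begin{proof}
For each $\epsilon>0$ there is $\delta>0$ such that every Jordan curve in $\hC$ of $d_\Xi$-diameter less than $\delta$ bounds a closed Jordan domain of $d_\Xi$-diameter less than $\epsilon$. Indeed, take a continuum $T\subset D$ off which $|\Xi|<\epsilon/3$. If the curve misses $T$, choose the side that misses $T$. Otherwise, for small $\delta$, the curve lies in a small disk in $D$, and we choose its inside.

Choose homeomorphisms $h_n$ with $\sup d_\Xi(\pi\circ h_n,\Pi_n)\to0$. By the Courant--Lebesgue lemma, for small $r$ and large $n$, every point is the center of a spherical disk $B$ of radius in $(r,\sqrt r)$ such that $h_n(\partial B)$ has $d_\Xi$-diameter less than $\delta$. If $\epsilon$ is small, the small side of this curve contains at most one of $h_n(0),h_n(1),h_n(\infty)$. The complement of $B$ contains at least two of $0,1,\infty$, so $h_n(B)$ is the small side. Hence the $\Pi_n$ are equicontinuous. A uniform limit of admissible maps is admissible.
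\end{proof}

Now suppose that $\Pi$ is admissible and $\Xi\circ\Pi\in W^{1,2}(\hC)$. Then $\Pi\in W^{1,2}_{\loc}(Y)$. Its coordinates satisfy the maximum and minimum principles, since $\Pi$ is a locally uniform limit of homeomorphisms. Such a map is differentiable almost everywhere and has property (N)~\cite{MM95,HK14}.

Let $R\subseteq Y$ be the set where $\Pi$ is differentiable with $J_\Pi\ne0$. Comparing winding numbers with those of $h_n$ gives $J_\Pi>0$ on $R$. A point of $R$ is isolated in its connected fiber, so it is the whole fiber. By~\eqref{eq:area}, $\Pi(Y\setminus R)$ is null. Thus
\[ F=(\Pi|_R)^{-1} \]
is defined almost everywhere in $D$.

The set $R$ is a countable union of sets on which $\Pi$ is bi-Lipschitz. Hence $F$ and $\Pi|_R$ have property (N), and both obey the chain rule for approximate derivatives almost everywhere. In particular, if $\psi$ and $\psi\circ\Pi$ are Sobolev functions, then
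\begin{equation}\label{eq:chain}
d(\psi\circ\Pi)=\Pi^*d\psi\qquad\text{almost everywhere on }R .
\end{equation}
For a $1$-form $\alpha$ on $Y$, we write $F^*\alpha$ for the form on $D$ whose pullback by $\Pi$ equals $\alpha$ on $R$.

\subsection{Collapsing sets of small area}\label{subsec:collapse}

The next lemma comes from~\cite{ACP05}. We include the short proof.

\begin{lemma}\label{lem:collapse}
Let $N\subset\C$ be open with finite area. There is a map $P:\C\to\C$, $1$-Lipschitz for the maximum norm, such that $|P(N)|=0$ and $\|P-\mathrm{id}\|_\infty\le C|N|^{1/2}$, where $C$ is absolute. Moreover, as $|N|\to0$, these maps satisfy $DP\to I$ in $L^2_{\loc}$.
\end{lemma}

\begin{proof}
Let $A$ be compact with $|A|>0$. Cover it by $n$ grid squares of side $t$, with $nt^2\le2|A|$. Order their centers by declaring $(x,y)\preceq(x',y')$ if $x'-x\ge|y'-y|$. After removing at most $\sqrt n$ chains, no chain has more than $\sqrt n$ elements, so the remaining centers form at most $\sqrt n$ antichains. A chain lies on a $1$-Lipschitz graph over the $x$-axis, and an antichain lies on one over the $y$-axis. After exchanging the axes if necessary, half of the area of $A$ is therefore covered by at most $\sqrt n$ strips $\{|y-\phi_i(x)|\le t\}$ with $\phi_i$ $1$-Lipschitz.

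Sort the $\phi_i$ pointwise, and successively replace $\phi_i$ by $\max(\phi_i,\phi_{i-1}+2t)$. The new strips have disjoint interiors and cover the old ones. Let $a(x,y)$ be the length of the part of the strips lying vertically below $(x,y)$, and consider the map $(x,y)\mapsto(x,y-a(x,y))$. Its second component has gradient $(0,1)$ off the strips and $(\phi_i',0)$ on them. So the map is $1$-Lipschitz for the maximum norm, and it does not increase area. It moves points by at most $3|A|^{1/2}$ and collapses each strip to a curve. The image of $A$ thus has area at most $|A|/2$.

Iterating, we obtain in the limit a $1$-Lipschitz map that sends $A$ to a null set and moves points by at most $C|A|^{1/2}$. Apply this to a compact exhaustion of $N$ and take a subsequential limit $P$. Jacobians are weakly continuous, so $J_P=0$ almost everywhere on $N$. Hence $|P(N)|=0$.

Finally, $|\partial_xP_1|+|\partial_yP_1|\le1$ gives $|\nabla P_1-(1,0)|\le2(1-\partial_xP_1)$. The integral of the right side over a square of side $L$ is at most $4L\|P-\mathrm{id}\|_\infty$. The same holds for $P_2$, and $DP$ is bounded. This proves the last claim.
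\end{proof}

\section{Flows and continuous approximation}\label{sec:flows}

In this section every point of $D$ is assumed to be polar. Our aim is a criterion for a function in $W$ to be locally approximable by continuous functions. A compactly supported $g\in W$ is called a \emph{stream function} if
\[ \int d\varphi\wedge dg=0\qquad\text{for all }\varphi\in\cF . \]
It is \emph{regular} if it belongs to $\cF$ and is compatible with every element of $\cF$.

\begin{proposition}\label{prop:stream}
If a stream function $g$ vanishes outside a closed square $S\subset D$, then there are regular stream functions $g_n$ such that $dg_n\to dg$ weakly in $\cH$.
\end{proposition}

We first decompose a flow into arcs, and then average the winding numbers of these arcs.

\subsection{Decomposition into arcs}

We use the following theorem of Paolini and Stepanov~\cite[Proposition 3.8 and Theorem 5.1]{PS12}, which extends a theorem of Smirnov~\cite{Smi94}. Let $T$ be a normal $1$-current, in the sense of~\cite{AK00}, in a complete separable metric space. Then
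\begin{equation}\label{eq:PS}
T=C+\int[\![\gamma]\!]\dd\eta(\gamma),\qquad\partial C=0,\qquad\mathbf M(T)=\mathbf M(C)+\int\operatorname{length}(\gamma)\dd\eta(\gamma).
\end{equation}
Here $\eta$ is a finite measure on injective rectifiable arcs, whose initial and terminal points are distributed according to $(\partial T)^-$ and $(\partial T)^+$.

\begin{lemma}\label{lem:arcs}
Let $Q\subset D$ be a closed square, let $g\in W$, and let $\nu$ be a finite signed measure on $\partial Q$ such that $\int_Qd\varphi\wedge dg=\int\varphi\dd\nu$ for all $\varphi\in\cF$. Then there are a Borel function $\theta:Q\to[0,1]$ and a finite measure $\eta$ on injective rectifiable arcs in $Q$, with both endpoints on $\partial Q$, such that the following hold for every $\varphi\in\cF$.
\begin{enumerate}[(a)]
\item $\int\mathsf H^1|_\gamma\dd\eta=\theta|\nabla g|\dd A$, and $\varphi$ is absolutely continuous along $\eta$-almost every $\gamma$.
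\item For every bounded Borel function $\omega$,
\[ \iint_\gamma\omega\,d\varphi\dd\eta=\int_Q\omega\theta\,d\varphi\wedge dg,\qquad\iint_\gamma|d\varphi|\dd\eta=\int_Q\theta\,|d\varphi\wedge dg| . \]
\item $\int_Q\theta\,d\varphi\wedge dg=\int\varphi\dd\nu$.
\item $\eta\{\gamma:z\in\gamma\}=0$ for every $z\in Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(\varphi_k)$ be dense in $\cF$, and choose $c_k>0$ with $\sum c_k(\|\varphi_k\|_\infty+\|d\varphi_k\|)<\infty$. Then $\Psi=(x,y,c_1\varphi_1,c_2\varphi_2,\dots)$ embeds $Q$ in $\ell^2$, and $b=(d\Psi_k\wedge dg)_k$ belongs to $L^1(Q;\ell^2)$.

Let $p$ be a Lipschitz function on $\ell^2$. Then $p\circ\Psi$ is a uniform limit on $Q$ of smooth functions of finitely many $\Psi_k$ with no larger Lipschitz constant. It therefore has finite energy, and $|d(p\circ\Psi)\wedge dg|\le\operatorname{Lip}(p)|b|$. It follows that
\[ T(\omega,p)=\int_Q(\omega\circ\Psi)\,d(p\circ\Psi)\wedge dg \]
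is a $1$-current with $\mathbf M(T)\le\int|b|$ and $\partial T=\Psi_\#\nu$. Its continuity in $p$ follows from weak compactness in $\cH$.

Apply~\eqref{eq:PS} and test with linear functions $p$. This gives an identity of $\ell^2$-valued measures,
\[ \Psi_\#(b\dd A)=\vec C+\int\dot\gamma\,\mathsf H^1|_\gamma\dd\eta , \]
where $\dot\gamma$ is the unit tangent and $\vec C$ has total variation at most $\mathbf M(C)$. The total variation of the left side is $\int|b|\ge\mathbf M(T)$. By~\eqref{eq:PS}, equality therefore holds in the triangle inequality. Since $\ell^2$ is strictly convex, we conclude that
\[ \int\mathsf H^1|_\gamma\dd\eta=\Psi_\#(\theta|b|\dd A)\quad\text{with }0\le\theta\le1, \]
and that $\dot\gamma=b/|b|$ almost everywhere along almost every $\gamma$. In particular, almost every arc lies in $\Psi(Q)$, and we identify it with an arc in $Q$.

The planar component of $b$ has length $|\nabla g|$, and $b=0$ where $\nabla g=0$. So the planar and $\ell^2$ length measures on almost every arc have the same null sets. This proves (a) and (b) for $\varphi=\varphi_k$, and (c) for these functions follows from $\partial C=0$. A general $\varphi$ is a limit of functions $\varphi_{k_j}$ with summable errors in $\cF$. By (b), this sequence converges in variation along almost every arc. Hence (a)--(c) hold for $\varphi$.

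For (d), let $\varphi(z)=1$ and $\supp\varphi\subset B(z,r)$. On an arc through $z$ that leaves $B(z,r)$, the variation of $\varphi$ is at least $1$. By (b), such arcs have measure at most $\|d\varphi\|\|dg\|$. Since $z$ is polar, they have measure zero. Now let $r\to0$.
\end{proof}

\subsection{Regular stream functions}

\begin{proof}[Proof of Proposition~\ref{prop:stream}]
Take a grid of small mesh $1/n$. After translating it, we may assume that each of its lines is a Lebesgue point of the $L^1$-valued family of tangential derivatives of $g$ on parallel lines. Let $Q$ be a closed grid square meeting $S$. Test $g$ against $\varphi\chi$, where $\varphi\in\cF$ and $\chi$ is a product of two piecewise linear functions approximating $\mathbf 1_Q$. In the limit,
\[ \int_Qd\varphi\wedge dg=\int_{\partial Q}\varphi\,dg . \]
So Lemma~\ref{lem:arcs} applies on each such $Q$, with $\nu=dg|_{\partial Q}$.

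\textbf{Step 1. The approximation.} Combine the functions $\theta$ from the different squares. Summing (c) gives $\int\theta\,d\varphi\wedge dg=0$ for all $\varphi\in\cF$. Thus $\theta\,dg$ is closed, and it equals $dg_n$ for a stream function $g_n$ that vanishes off $S$. We have $\|dg_n\|\le\|dg\|$. By (c) with $\varphi=x,y$, the form $dg-dg_n$ has mean zero on each grid square. It is dominated by $|dg|$, so it tends to zero as a distribution, and hence weakly in $\cH$.

\textbf{Step 2. Continuity.} Fix $Q$. Close each arc $\gamma$ to a Jordan curve by moving radially outward from its endpoints and following the boundary of the doubled square counterclockwise. Let $n_\gamma(z)\in\{0,\pm1\}$ be the winding number of this curve around $z\in Q\setminus\gamma$. By (d) and dominated convergence,
\[ G(z)=\int n_\gamma(z)\dd\eta(\gamma) \]
is continuous on the closed square $Q$. For a smooth $1$-form $\omega$ supported inside $Q$, Green's formula and (b) give
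\[ \int G\,d\omega=\iint_\gamma\omega\dd\eta=\int\omega\wedge\theta\,dg . \]
So $g_n-G$ is constant on $Q$. The traces of $g_n$ from adjacent squares agree, and therefore $g_n\in\cF$. By (c), its derivative along $\partial Q$ is $\nu$. In particular, almost every level set of $g_n$ meets the grid in a finite set.

\textbf{Step 3. Compatibility.} Since $dg_n\wedge dg=0$, part (b) shows that $g_n$ is constant on almost every arc. Suppose that a component of $\{g_n>t\}$ or $\{g_n<t\}$ were relatively compact in the interior of $Q$. Almost every arc would miss it, because the arcs reach $\partial Q$. By (a), $g_n$ would then be constant on it, which is impossible. So $g_n$ satisfies the maximum and minimum principles inside $Q$. By a theorem of Ntalampekos~\cite{Nta20}, almost every level set of a continuous $W^{1,1}_{\loc}$ function with this property is an embedded $1$-manifold.

Let $\varphi\in\cF$, and let $Z$ be a Borel null set. Choose a $\sigma$-compact family $\Gamma$ of arcs, of full $\eta$-measure, such that on each $\gamma\in\Gamma$ the function $g_n$ is constant, $\varphi$ is absolutely continuous, and $\mathsf H^1(\gamma\cap Z)=0$. Then $\varphi(\gamma\cap Z)$ has length zero for each $\gamma\in\Gamma$.

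By (a), the union of $\Gamma$ has full measure for $|\nabla g_n|\dd A$ on $Q$. By the coarea formula, for almost every $t$ it therefore meets each of the countably many components of $\{g_n=t\}\cap\operatorname{int}Q$. An arc of $\Gamma$ that meets such a component contains it, since the arc is injective, stays in the level set, and has both endpoints on $\partial Q$. Hence $\varphi(Z\cap\{g_n=t\})$ has length zero for almost every $t$. By Fubini's theorem, $(g_n,\varphi)(Z)$ is null.
\end{proof}

Fix a countable family $\cG$ of regular stream functions that is dense, for the norm $\|dg\|$, among all regular stream functions.

\begin{corollary}\label{cor:approx}
Let $v\in W$ satisfy $\int dv\wedge dg=0$ for all $g\in\cG$. For every closed square $S\subset D$ there are $v_k\in\cF$ such that $v_k\to v$ almost everywhere on $S$ and $\int_S|dv_k-dv|_\mu^2\to0$.
\end{corollary}

\begin{proof}
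Suppose that $dv|_S$ is not in the closure of $\{d\varphi|_S:\varphi\in\cF\}$. Then there is $\alpha\in\cH$, vanishing off $S$, such that $\int d\varphi\wedge\alpha=0$ for all $\varphi\in\cF$ but $\int dv\wedge\alpha\neq0$. The form $\alpha$ is closed, so $\alpha=dg$ for a stream function $g$ that vanishes off $S$. This contradicts Proposition~\ref{prop:stream}. Almost everywhere convergence follows from the Poincar\'e inequality, after adjusting constants and passing to a subsequence.
\end{proof}

\section{Models of the conformal structure}\label{sec:models}

An admissible map $\Pi$ \emph{retains} $\psi\in\cF$ if $\psi\circ\Pi\in W^{1,2}(\hC)$ and
\begin{equation}\label{eq:retain}
\int(\omega\circ\Pi)\,|\nabla(\psi\circ\Pi)|^2\dd A\le\int_D\omega\,|d\psi|_\mu^2\dd A\qquad\text{for all }0\le\omega\in C(\hD).
\end{equation}
A \emph{model} is an admissible map that retains $C_c^\infty(D)$ and the components of $\Xi$. It is \emph{tight} if $|Y\setminus R|=0$.

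Suppose that $\Pi_n\to\Pi$ uniformly, that $\psi_n\to\psi$ in $\cF$, and that $\Pi_n$ retains $\psi_n$. Then $\Pi$ retains $\psi$, by weak lower semicontinuity. Together with Lemma~\ref{lem:compact}, this shows that the models retaining a given family form a compact set. We first describe their properties and then prove that they exist. Polarity is not needed here.

\subsection{Basic properties}

\begin{lemma}\label{lem:model}
Let $\Pi$ be a model, and let $\psi$ be retained by $\Pi$.
\begin{enumerate}[(a)]
\item $\|F^*\alpha\|^2=\int_R|\alpha|^2$ for every $1$-form $\alpha$ on $Y$.
\item $d\psi=F^*d(\psi\circ\Pi)$, and $\nabla(\psi\circ\Pi)=0$ almost everywhere off $R$.
\item If $\beta\in C_c^\infty(Y)$, then $\beta\circ F\in W$, $d(\beta\circ F)=F^*d\beta$, and $\int d(\beta\circ F)\wedge d\psi=0$.
\item $F\in W^{1,1}_{\loc}(D)$, and $F$ satisfies~\eqref{eq:beltrami}.
\end{enumerate}
\end{lemma}

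\begin{proof}
Apply~\eqref{eq:retain} to test functions that agree with a linear function on $\supp\omega$, and change variables on $R$. For almost every $w\in R$ and all covectors $\xi$, we obtain
\[ |D\Pi(w)^*\xi|^2/J_\Pi(w)\le|\xi|^2_{\mu(\Pi(w))} . \]
Both quadratic forms have determinant one, so they are equal. This proves (a), and shows that $(D\Pi)^{-1}$ satisfies~\eqref{eq:beltrami}. By~\eqref{eq:chain} and (a), $\int_R|\nabla(\psi\circ\Pi)|^2=\cE(\psi)$. Now (b) follows from~\eqref{eq:retain} with $\omega=1$.

Let $\psi_1,\psi_2\in C_c^\infty(D)$. By (b) and integration by parts in $Y$,
\[ \int_D(\beta\circ F)\,d\psi_1\wedge d\psi_2=\int_Y\beta\,d(\psi_1\circ\Pi)\wedge d(\psi_2\circ\Pi)=-\int_D\psi_1\,F^*d\beta\wedge d\psi_2 . \]
Taking $\psi_2$ equal to a coordinate near $\supp\psi_1$ gives $d(\beta\circ F)=F^*d\beta$. Similarly, $\int_Dd(\beta\circ F)\wedge d\psi=\int_Yd\beta\wedge d(\psi\circ\Pi)=0$. This proves (c). Since $\Pi$ is proper, the coordinates of $F$ are locally of the form $\beta\circ F$, and (d) follows.
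\end{proof}

\begin{lemma}\label{lem:tight}
If a family $\cL\subset\cF$ is retained by a model, then it is retained by a tight model.
\end{lemma}

\begin{proof}
The pairs $(\Pi,w)$, where $\Pi$ is a model retaining $\cL$ and $\Pi(w)=a_2$, form a nonempty compact set. On it $w\notin\{0,1,\infty\}$. Choose a pair that maximizes $\operatorname{Re}w$, and suppose that $|Y\setminus R|>0$.

Let $\kappa$ be bounded and vanish off $Y\setminus R$. For small real $t$, let $T_t$ be the quasiconformal map with coefficient $t\kappa$ that fixes $0,1,\infty$. By Lemma~\ref{lem:model}(b), every retained function has zero gradient where $T_t$ is not conformal. So $\Pi\circ T_t^{-1}$ is again a model retaining $\cL$. By~\cite[Chapter V]{Ahl06},
\[ \frac{d}{dt}T_t(w)\Big|_{t=0}=-\frac1\pi\int\kappa(\zeta)\frac{w(w-1)}{\zeta(\zeta-1)(\zeta-w)}\dd A(\zeta). \]
The kernel does not vanish, so a suitable $\kappa$ makes this derivative positive. This contradicts maximality.
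\end{proof}

\subsection{Construction of models}

\begin{proposition}\label{prop:model}
Every countable family $\cL\subset\cF$ of pairwise compatible functions is retained by a tight model.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:tight} and compactness, it is enough to find a model when $\cL$ is finite. Let $\Psi:\hC\to\mathbb R^m$ list the components of $\Xi$ and the members of $\cL$. Each pair $(\Psi_i,\Psi_k)$ with $i\ne k$ has property (N), and its Jacobian is integrable on $D$.

\textbf{Step 1. Smooth approximations of bounded area.} Let $P$ be one of these pairs. Call $z\in D$ \emph{simple} for $P$ if $J_P(z)\neq0$ and the rescalings $r^{-1}(P(z+r\,\cdot)-P(z))$ converge to $DP(z)$ in $W^{1,1}$ of the unit disk as $r\to0$. The second condition holds almost everywhere. By~\eqref{eq:area} and property (N), almost every value of $P$ has only simple preimages, and the number of preimages is integrable.

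Fix $t>0$. Choose $\tau$ uniformly in $[0,t)^m$, and put $\Lambda_i=\tau_i+t\mathbb Z$. A \emph{crossing} is a point $z$ such that $\Psi_i(z)\in\Lambda_i$ for at least two indices $i$. The expected number of crossings is at most $Ct^{-2}$, with $C$ independent of $t$. Almost surely, $0\notin\Lambda_i$ for all $i$, and each crossing involves exactly two indices and is simple for the corresponding pair. Fix $\tau$ with these properties and with at most $Ct^{-2}$ crossings.

Let $z$ be a crossing for the pair $P$, and let $L=DP(z)$. By Fubini's theorem there are arbitrarily small $s$ such that
\[ E(\zeta):=P(z+\zeta)-P(z)-L\zeta\quad\text{satisfies}\quad|E(\zeta)|<\tfrac12|L\zeta|\quad\text{for }|\zeta|=s . \]
For $0\le r\le1$ and $|\zeta|=s$, redefine $P(z+r\zeta)$ as $P(z)+rL\zeta+(2r-1)^+E(\zeta)$. If $s$ is small, this changes $\Psi$ by less than $t$, creates no new crossing, and makes $P$ affine near $z$. Do this at every crossing. Then approximate the result uniformly by a smooth map $\Psi'$, leaving each pair unchanged near its crossings. By compactness, a close enough approximation has no new crossings.

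Let $\lambda_i:\mathbb R\to\mathbb R$ be smooth and nondecreasing, with $|\lambda_i-\mathrm{id}|\le t$. We require that it increase by $t$ on a short interval around each point of $\Lambda_i$ and be locally constant elsewhere. Set $\Theta_i=\lambda_i\circ\Psi_i'$. If the intervals are short enough, the forms $d\Theta_i\wedge d\Theta_k$ are supported near the crossings, and each crossing contributes $t^2$. Hence
\begin{equation}\label{eq:bounded-area}
\sum_{i<k}\int_{\hC}|d\Theta_i\wedge d\Theta_k|\le C,\qquad\max_i\|\Theta_i-\Psi_i\|_\infty\le3t .
\end{equation}

\textbf{Step 2. A parametrization of finite energy.} Add a small multiple of the round metric to the pullback of the Euclidean metric by $\Theta$. By~\eqref{eq:bounded-area}, we obtain a smooth metric on $\hC$ of area at most $C+1$. Let $h$ be its orientation-preserving conformal parametrization by the standard sphere, with $h(0)=a_0$, $h(1)=a_1$ and $h(\infty)=\infty$. The Dirichlet integral of $\Theta\circ h$ is at most $2(C+1)$. Let $t\to0$. By Lemma~\ref{lem:compact}, a subsequence of the maps $\pi\circ h$ converges to an admissible map $\Pi_0$, and $\Psi\circ\Pi_0\in W^{1,2}(\hC)$.

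\textbf{Step 3. Correcting the conformal structure.} Let $Y_0$ and $R_0$ be the sets associated with $\Pi_0$. Since $\Pi_0(Y_0\setminus R_0)$ is null, compatibility shows that each pair $(\Psi_i,\Psi_k)\circ\Pi_0$ maps $\hC\setminus R_0$ to a null set. By~\eqref{eq:area}, $D(\Psi\circ\Pi_0)$ has rank at most one almost everywhere off $R_0$.

Define a measurable conformal structure $\sigma_n$ on $\hC$, of distortion at most $n$, as follows.
\begin{itemize}
\item On the part $R_n$ of $R_0$ where the pullback of $\mu$ by $D\Pi_0$ has distortion at most $n$, use this pullback.
\item On $R_0\setminus R_n$, use the standard structure.
\item Off $R_0$, use a structure that multiplies by $1/n$ the squared length of the mutually parallel covectors $d(\Psi_i\circ\Pi_0)$.
\end{itemize}
Let $T_n$ be the quasiconformal map that fixes $0,1,\infty$ and carries $\sigma_n$ to the standard structure. The map $\Pi_n=\Pi_0\circ T_n^{-1}$ is admissible.

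Let $\psi$ be a component of $\Psi$ or an element of $C_c^\infty(D)$, and hence a smooth function of $\Psi$. By~\eqref{eq:chain}, the map $\Pi_n$ satisfies~\eqref{eq:retain} up to an error of at most
\[ \|\omega\|_\infty\Bigl(\int_{R_0\setminus R_n}|\nabla(\psi\circ\Pi_0)|^2+\frac1n\int_{\hC}|\nabla(\psi\circ\Pi_0)|^2\Bigr), \]
which tends to zero. By Lemma~\ref{lem:compact} and lower semicontinuity, a subsequence of $(\Pi_n)$ converges to a model retaining $\cL$.
\end{proof}

\section{From models to homeomorphic solutions}\label{sec:solutions}

We again assume that every point is polar, so that the family $\cG$ is available. In a model, smooth test functions of small energy exist at every point of $Y$. Section~\ref{subsec:transfer} moves finitely many of them to $D$, and Section~\ref{subsec:proof} iterates this operation.

\subsection{Transfer of test functions}\label{subsec:transfer}

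We need the following topological fact. A proper surjection between open subsets of the plane, whose fibers are continua with connected complement, can be approximated by diffeomorphisms within any prescribed positive continuous error. Approximation by homeomorphisms is~\cite[Theorem A]{Sie72}, and their smoothing is~\cite[Theorem 6.3]{Mun60}.

\begin{proposition}\label{prop:transfer}
Let $\Pi$ be a tight model retaining $\cG$. Let $\beta_1,\dots,\beta_m\in C_c^\infty(Y)$ and $\epsilon>0$. There is a continuous map $\Phi:D\to\C$ such that the functions $b_i=\beta_i\circ\Phi$ are compactly supported, pairwise compatible elements of $\cF$, and
\begin{equation}\label{eq:transfer}
\sup_{z\in D}d_\Xi\bigl(\Pi(\Phi(z)),z\bigr)<\epsilon,\qquad\|db_i-F^*d\beta_i\|<\epsilon .
\end{equation}
\end{proposition}

\begin{proof}
Let $\delta>0$ be small. By tightness there is a nonempty open set $N\subsetneq Y$ that contains $Y\setminus R$ and has $|N|<\delta$. The points of $Y\setminus N$ are whole fibers. Hence $O=\Pi(N)=D\setminus\Pi(Y\setminus N)$ is open, $\Pi^{-1}(O)=N$, and $\Pi:N\to O$ is proper. By Lemma~\ref{lem:model}(a),
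\begin{equation}\label{eq:energy-O}
\int_O|dF|_\mu^2=2|N|<2\delta ,
\end{equation}
where the energies of the two components of $F$ are added.

\textbf{Step 1. A continuous replacement for $F$.} Choose a smooth $e:O\to(0,\delta)$ with $|\nabla e|\le1/10$ and $e\le\dist(\cdot,\C\setminus O)/10$. Choose a diffeomorphism $h:N\to O$ with $|h-\Pi|\le e\circ\Pi$. Then $\psi=h\circ F$ satisfies $|\psi(z)-z|\le e(z)$ almost everywhere in $O$.

Take a locally finite smooth partition of unity $(\chi_j)$ on $O$, with $\supp\chi_j$ contained in a closed square $S_j\subset O$. We take the family $(S_j)$ to be locally finite too. On $S_j$, each component of $\psi$ has the form $\beta\circ F$ with $\beta\in C_c^\infty(Y)$. By Lemma~\ref{lem:model}(c) and Corollary~\ref{cor:approx}, there are continuous maps $\psi_{j,k}$ that converge to $\psi$ on $S_j$, almost everywhere and in energy, as $k\to\infty$.

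Replace $\psi_{j,k}(z)$ by its nearest point in $\overline{B(z,2e(z))}$. This changes the map on a set whose measure tends to zero. On that set the new energy density is at most $C_j(|d\psi_{j,k}|_\mu^2+K)$, which is uniformly integrable in $k$. So both kinds of convergence persist. Define
\[ \tilde\psi=\sum_j\chi_j\psi_{j,k_j},\qquad\widetilde\Phi=h^{-1}\circ\tilde\psi:O\to N . \]
This makes sense because $|\tilde\psi(z)-z|\le2e(z)$ by convexity. On any compact subset of $O$, the map $\widetilde\Phi$ converges to $F$ in energy as the finitely many relevant $k_j$ tend to infinity. By local finiteness and~\eqref{eq:energy-O}, we can therefore choose the $k_j$ so that
\begin{equation}\label{eq:energy-tilde}
\int_O|d\widetilde\Phi|_\mu^2<3\delta .
\end{equation}
If $z'=\Pi(\widetilde\Phi(z))$, then $|z'-z|\le e(z')+2e(z)\le3e(z)+|z'-z|/10$. Hence
\begin{equation}\label{eq:near}
|\Pi(\widetilde\Phi(z))-z|\le4e(z)\qquad\text{for }z\in O .
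\end{equation}

Set $\widetilde\Phi=F$ on $D\setminus O$. The fiber over each $z_0\in D\setminus O$ is a single point. By properness and~\eqref{eq:near}, both $\widetilde\Phi(z)$ and $F(z)$ tend to $F(z_0)$ as $z\to z_0$. Thus $\widetilde\Phi$ is continuous on $D$.

Let $v$ be a component of $\widetilde\Phi-F$. For $s>0$, the truncation $\operatorname{sgn}(v)(|v|-s)^+$ vanishes near $D\setminus O$, so it belongs to $W$. Its energy is bounded uniformly in $s$, by~\eqref{eq:energy-O} and~\eqref{eq:energy-tilde}. Letting $s\to0$ gives $v\in W$. So $\widetilde\Phi\in W^{1,1}_{\loc}(D)$, with locally finite energy.

\textbf{Step 2. Collapsing.} Let $P$ be the map given by Lemma~\ref{lem:collapse} for $N$, and put $\Phi=P\circ\widetilde\Phi$. The set $\Phi(O)\subseteq P(N)$ is null. On $D\setminus O$ we have $\Phi=P\circ F$, which has property (N). So $\Phi$ has property (N), and so does each pair $(b_i,b_k)=(\beta_i,\beta_k)\circ\Phi$.

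For small $\delta$, the first bound in~\eqref{eq:transfer} follows from~\eqref{eq:near}, the bound on $P-\mathrm{id}$, and uniform continuity of $\Pi$. Decreasing $\epsilon$ if necessary, this bound also shows that $b_i$ has compact support. Hence $b_i\in\cF$.

On $O$, the forms $db_i$ and $F^*d\beta_i$ both have energy $O(\delta)$, by~\eqref{eq:energy-O} and~\eqref{eq:energy-tilde}. Almost everywhere on $D\setminus O$ we have $db_i=F^*d(\beta_i\circ P)$. Therefore
\[ \|db_i-F^*d\beta_i\|^2\le O(\delta)+\int|\nabla(\beta_i\circ P-\beta_i)|^2\dd A . \]
By Lemma~\ref{lem:collapse}, the right side tends to zero with $\delta$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:construction} and~\ref{thm:main}}\label{subsec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:construction}]
We may assume that $\epsilon<1/4$. Let $(A_k)$ be a compact exhaustion of $D$, with $A_k\subset\operatorname{int}A_{k+1}$.

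\textbf{Step 1. The induction.} We construct finite families $\cL_k=\{b_1^k,\dots,b_{m_k}^k\}$ of compactly supported, pairwise compatible functions in $\cF$. We start with $\cL_1=\{u\}$ and require the following.
\begin{enumerate}[(i)]
\item For $i\le m_k$, $\ \|b_i^{k+1}-b_i^k\|_\infty+\|db_i^{k+1}-db_i^k\|<2^{-k}\epsilon$.
\item For each $z\in A_k$ there is an index $i$ such that $b_i^{k+1}(z)=1$, $\|db_i^{k+1}\|<2^{-k}$, and $b_i^{k+1}$ vanishes at all points of $d_\Xi$-distance at least $2^{-k}$ from $z$.
\end{enumerate}
Suppose that $\cL_k$ is given. The members of $\cG$ are compatible with every element of $\cF$. So Proposition~\ref{prop:model} gives a tight model $\Pi_k$ retaining $\cG\cup\cL_k$. Write $Y_k=\Pi_k^{-1}(D)$.

For $i\le m_k$, choose $\beta_i\in C_c^\infty(Y_k)$ close to $b_i^k\circ\Pi_k$, both uniformly and in Dirichlet norm. Next, points have zero capacity in the plane, and $\Pi_k^{-1}(A_{k+1})$ is compact. We can therefore choose finitely many further functions $\beta_i\in C_c^\infty(Y_k)$ such that the sets $\{\beta_i=1\}$ cover $\Pi_k^{-1}(A_{k+1})$, each $\|\nabla\beta_i\|_{L^2}$ is less than $2^{-k-1}$, and each $\Pi_k(\supp\beta_i)$ has $d_\Xi$-diameter less than $2^{-k-1}$.

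Apply Proposition~\ref{prop:transfer} to all the $\beta_i$, with a sufficiently small error, and put $b_i^{k+1}=\beta_i\circ\Phi$. For $i\le m_k$, this function is uniformly close to $b_i^k\circ\Pi_k\circ\Phi$, and hence to $b_i^k$. By Lemma~\ref{lem:model}(a) and (b), its differential is close to $db_i^k$. This gives (i). For $z\in A_k$, the first bound in~\eqref{eq:transfer} places $\Phi(z)$ in $\Pi_k^{-1}(A_{k+1})$. So one of the new $\beta_i$ equals $1$ at $\Phi(z)$, and (ii) follows from~\eqref{eq:transfer}.

\textbf{Step 2. The limit is injective.} By (i), each $b_i^k$ converges in $\cF$ to a function $b_i$. A subsequential limit of $(\Pi_k)$ is a model retaining all the $b_i$. By Lemma~\ref{lem:tight}, there is also a tight model $\Pi$ retaining them.

Suppose that a fiber $\Pi^{-1}(z)$, $z\in D$, is not a point. Fix a nondegenerate continuum $T\subset D\setminus\{z\}$. Then $\Pi^{-1}(z)$ and $\Pi^{-1}(T)$ are disjoint nondegenerate continua, so the condenser they form has positive capacity. On the other hand, by (i) and (ii), for every large $k$ there is an index $i$ with
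\[ b_i(z)\ge3/4,\qquad|b_i|\le1/4\ \text{ on }T,\qquad\|db_i\|\le2^{1-k}. \]
The function $b_i\circ\Pi$ is continuous, lies in $W^{1,2}(\hC)$, and has Dirichlet norm at most $2^{1-k}$. Letting $k\to\infty$ gives a contradiction.

Thus $\Pi:Y\to D$ is a proper continuous bijection, and hence a homeomorphism. By Lemma~\ref{lem:model}(d), its inverse $f$ is a homeomorphic solution. Both $\Pi$ and $\Pi|_R^{-1}$ have property (N), and $Y\setminus R$ is null. This gives (a). Part (b) holds with $\tilde u=b_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Sufficiency follows from Theorem~\ref{thm:construction}. Conversely, let $f$ be a homeomorphic solution. A planar $W^{1,1}_{\loc}$ homeomorphism is differentiable almost everywhere. For $\beta\in C_c^\infty(f(D))$, equation~\eqref{eq:beltrami} and the area formula give
\[ \cE(\beta\circ f)=\int_D|\nabla\beta|^2(f)\,J_f\dd A\le\int|\nabla\beta|^2\dd A . \]
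Taking for $\beta$ logarithmic cutoffs at $f(z)$ shows that $z$ is polar.
\end{proof}

The necessity argument applies on any open subset of $D$, so Corollary~\ref{cor:local} follows as well.

\section{Uniqueness and an example}\label{sec:uniqueness}

We first deduce the uniqueness criterion. We then show that continuous test functions cannot be replaced by Lipschitz ones in Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:uniqueness}]
By Theorem~\ref{thm:main}, every point is polar. Let $f_0$ be a solution given by Theorem~\ref{thm:construction}, and let $\Pi=f_0^{-1}:Y\to D$. If (a) or (b) holds for one homeomorphic solution, it holds for all of them. So we may assume that $f=f_0$. Homeomorphic solutions have locally integrable Jacobian, so (b) implies (a).

Assume (c). Let $u\in\cF$ have compact support, and let $\beta,\chi\in C_c^\infty(Y)$. Apply (c) to $u\cdot(\beta\circ f)$ and $\chi\circ f$, and change variables. Since $\Pi$ is tight, this gives
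\[ \int_Y\bigl(\beta\,\Pi^*du+(u\circ\Pi)\,d\beta\bigr)\wedge d\chi=0 . \]
Taking $\chi$ equal to a coordinate near $\supp\beta$, we find that $u\circ\Pi\in W^{1,2}$, with differential $\Pi^*du$. Now let $\phi$ be a solution as in (b). Its real and imaginary parts have energy density $J_\phi$, so they agree locally with functions in $\cF$. Hence $\phi\circ\Pi\in W^{1,2}_{\loc}(Y)$, and $\bar\partial(\phi\circ\Pi)=0$ by the chain rule. Weyl's lemma gives (b).

Finally, assume (a), and let $u,v\in\cF$ have compact support. Apply Theorem~\ref{thm:construction} to $u$ and to $v$ separately, obtaining $\tilde u$ and $\tilde v$. By (a), the two resulting solutions differ from $f$ by conformal maps. So $\tilde u\circ\Pi$ and $\tilde v\circ\Pi$ have finite Dirichlet integral on $Y$. They tend to zero at the boundary of $Y$, so their extensions by zero lie in $W^{1,2}(\hC)$. By~\eqref{eq:chain} and tightness,
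\[ \int_Dd\tilde u\wedge d\tilde v=\int_{\hC}d(\tilde u\circ\Pi)\wedge d(\tilde v\circ\Pi)=0 . \]
Letting $\epsilon\to0$ gives (c).
\end{proof}

\begin{proposition}\label{prop:example}
There is a compactly supported Beltrami coefficient on $\C$, with $K\in L^1_{\loc}$, for which~\eqref{eq:beltrami} has a homeomorphic solution, although $\cE(u)\ge c>0$ for every Lipschitz function $u$ supported in $[-1,1]^2$ with $u(0)=1$.
\end{proposition}

\begin{proof}
We use Ponomarev's construction; see~\cite[Chapter 4]{HK14}. Fix $0<\epsilon\le1/4$, and build two Cantor sets in the unit square. At each stage, every square is divided into quarters, and each quarter is shrunk concentrically. The squares of generation $n$ have side $2^{-n}(1-\epsilon+\epsilon2^{-n})$ for the first set and $4^{-n}$ for the second.

Map the frames of the first construction radially onto those of the second. This gives a $(C/\epsilon)$-Lipschitz homeomorphism of the square that fixes its boundary. It is locally bi-Lipschitz off the first Cantor set. That set has area $(1-\epsilon)^2$, and the derivative vanishes almost everywhere on it.

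Tile $[-1,1]^2\setminus\{0\}$ by twelve squares of side $2^{-k}$ for each $k\ge1$. Place in each of them a scaled copy of this map, with $\epsilon=(k+1)^{-2}$, and use the identity elsewhere. Since $\sum4^{-k}k^4<\infty$, we obtain a homeomorphism $\Pi\in W^{1,2}_{\loc}(\C)$ of finite distortion. By~\cite[Chapter 1]{HK14}, its inverse $f$ is a $W^{1,1}_{\loc}$ homeomorphism of finite distortion. Let $\mu$ be the Beltrami coefficient of $f$. A change of variables gives $K\in L^1_{\loc}$.

Let $Z$ be the complement in $[-1,1]^2$ of the union of the Cantor sets. Then $\int_Z|w|^{-2}\dd A\le C\sum k^{-2}<\infty$. For $u$ as in the statement, the function $v=u\circ\Pi$ has Dirichlet integral $\cE(u)$, and its gradient vanishes almost everywhere off $Z$. Integrating along rays from the origin gives
\[ 2\pi\le\int_Z\frac{|\nabla v(w)|}{|w|}\dd A\le\cE(u)^{1/2}\Bigl(\int_Z|w|^{-2}\dd A\Bigr)^{1/2}. \qedhere \]
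\end{proof}

The solution $f$ in this example maps a null set onto a set of positive area. Theorem~\ref{thm:construction} provides a second solution that does not, so uniqueness fails for this coefficient.

\end{document}
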